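\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{maintheo}{Theorem}
\renewcommand{\themaintheo}{\Alph{maintheo}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CAT}{\mathrm{CAT}}

\title[Extra-large Artin groups are CAT(0)]{Bent walls and CAT(0) structures for Artin groups of extra-large type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Artin group of extra-large type (all labels at least $4$) is the fundamental group of a compact, locally $\CAT(0)$, piecewise Euclidean complex of dimension at most three. Haettel had shown this for labels at least $5$. We also prove that all standard parabolic subgroups are convex cocompact, and we deduce the Baum--Connes conjecture for these groups. The construction uses right-angled polygons to give all dihedral subgroups the same geometry near the base point, and then fills the short loops in the link with Euclidean tetrahedra.
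\end{abstract}

\maketitle

\section{Introduction}\label{Section:Introduction}

In \cite{BM} Brady and McCammond constructed nonpositively curved $2$-complexes for the three-generator Artin groups of large type, and for some other Artin groups whose defining graphs can be suitably oriented. In \cite{Hae} Haettel passed to dimension three and removed every restriction on the shape of the graph, at the price of assuming that all labels are at least $5$. This paper deals with the classical class of Appel and Schupp \cite{AS}, in which the label $4$ is allowed too.

\begin{defi}
Let $\Gamma$ be a finite simplicial graph with vertex set $V$, in which each edge $e=\{a,b\}$ has an integer label $m_e\geq 2$. The \textit{Artin group} $A_\Gamma$ has generating set $V$ and one relation $aba\cdots=bab\cdots$ for each edge $e=\{a,b\}$, with $m_e$ letters on each side. It is of \textit{large}, \textit{extra-large} or \textit{XXL type} if all labels are at least $3$, $4$ or $5$ respectively. A subgroup generated by a subset of $V$ is a \textit{standard parabolic subgroup}.
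\end{defi}

A group is $\CAT(0)$ if it acts properly and cocompactly by isometries on a $\CAT(0)$ space. Which Artin groups are $\CAT(0)$ is one of the basic questions about them (see \cite{Cha}). Apart from the groups above, the known examples include right-angled Artin groups \cite{CD}, certain two-dimensional ones \cite{BC}, three-dimensional ones of type FC \cite{Bel}, and braid groups on few strands \cite{HKS}. The recent preprint \cite{OAI} gives an Artin group that is not $\CAT(0)$, so some hypothesis is needed. Artin groups of extra-large type are biautomatic \cite{Pei}, systolic \cite{HO} and hierarchically hyperbolic \cite{HMS}, which makes the following case a natural one.

\begin{prob}\label{Problem:XL}
Is every Artin group of extra-large type $\CAT(0)$?
\end{prob}

As far as we know, this was open already for the complete graph on four vertices with all labels $4$. Our main result solves Problem \ref{Problem:XL}.

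\begin{maintheo}\label{MainTheorem:CAT0}
Every Artin group $A_\Gamma$ of extra-large type is the fundamental group of a compact, locally $\CAT(0)$, piecewise Euclidean complex $Z_\Gamma$ of dimension at most $3$.
\end{maintheo}

The notion of a bent wall comes from the work of Odrzyg\'o\'zd\'z on random groups \cite{Odr}. The walls of Ollivier and Wise \cite{OW} join antipodal edges of $2$-cells. Where such walls are unsuitable, he \textit{bends} them, so that they join edges which are not antipodal (see \cite{MP} for an earlier modification of walls). In a hexagon his bent walls join edges separated by exactly one edge. Our walls have a similar pattern along the alternating words $abab\cdots$. Walls alone cannot prove Theorem \ref{MainTheorem:CAT0}, because our groups are not cocompactly cubulated once $\Gamma$ contains a cycle \cite{HJP}. Instead, the right-angled polygons dual to them define the metric in two of the three dimensions. This makes the geometry near the base point independent of the labels. It also provides two coordinates, transverse to the bent walls, which control the geodesics in the link. No theorem about random groups is needed.

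The general plan is Haettel's \cite{Hae}: each dihedral subgroup acts on the product of a tree of polygons and a line, with a small slope, and the quotients are glued along circles. His polygons have obtuse angles, which is impossible for the label $4$. With right angles, every triangle of $\Gamma$ creates loops of length less than $2\pi$ in the link. The new step is to fill these loops with tetrahedra, and the main work is to show that the other corners of the tetrahedra create no new short loops.

We construct $Z_\Gamma$ in Sections \ref{Section:Bent_walls} and \ref{Section:Complex}, describe the link in Section \ref{Section:Link}, and prove Theorem \ref{MainTheorem:CAT0} in Section \ref{Section:No_short_loops}. The following two statements are derived in Section \ref{Section:Consequences}.

\begin{maintheo}\label{MainTheorem:Convex}
The metric on $Z_\Gamma$ can be chosen so that every standard parabolic subgroup acts cocompactly on a closed convex subset of the universal cover.
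\end{maintheo}

\begin{cor}\label{Corollary:BC}
Artin groups of extra-large type satisfy the Baum--Connes conjecture.
\end{cor}

\section{Preliminaries}\label{Section:Preliminaries}

We collect here the facts about curvature that will be used. The numbers refer to \cite{BH}.

\begin{itemize}
\item A finite piecewise Euclidean complex is isometric, near each point, to the cone over the link of that point. This cone is $\CAT(0)$ if and only if the link is $\CAT(1)$ (I.7.39, II.3.14).
\item Gluing complete $\CAT(0)$ spaces along closed convex subsets gives a $\CAT(0)$ space (II.11.1).
\item A metric graph without cycles of length $<2\pi$ is $\CAT(1)$, and so is its spherical suspension (II.3.15).
\item A flag simplicial complex is $\CAT(1)$ in the \textit{all-right} spherical metric, where all edges have length $\pi/2$ (II.5.18). Distinct non-adjacent vertices of such a complex are at distance at least $\pi$.
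\item In a $\CAT(1)$ space a local geodesic of length at most $\pi$ is a geodesic (II.1.4).
\end{itemize}

\begin{theorem}[{\cite[Sections 2 and 3.1]{Bow}, \cite[II.4.16]{BH}}]\label{Theorem:Bowditch}
Let $L$ be a compact geodesic space that is locally $\CAT(1)$ but not $\CAT(1)$. Then $L$ contains an isometrically embedded circle of length $<2\pi$ that cannot be homotoped to a shorter loop through loops of length $<2\pi$.
\end{theorem}

We call such a circle a \textit{systole}. One takes a shortest closed local geodesic. Bowditch shows that every shorter loop can be contracted through loops of length $<2\pi$, whereas a closed local geodesic cannot.

\section{Bent walls for dihedral Artin groups}\label{Section:Bent_walls}

Throughout this section $e=\{a,b\}$ is an edge with label $m\geq4$, and $A_e$ is the Artin group of this edge.

\begin{defi}[bent walls]\label{Definition:Bent_walls}
Let $\Pi$ be an oriented $m$-gon with sides indexed by $\Z/m$. The $i$-th \textit{bent wall} is an arc joining the point three quarters of the way along side $i-1$ to the point one quarter of the way along side $i+1$. Two bent walls cross exactly when their indices are consecutive. We identify $\Pi$ with the square complex dual to these walls. It consists of $m$ squares around a central vertex, one for each corner of $\Pi$. We make them Euclidean squares of side $\frac12$.
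\end{defi}

Thus $\Pi$ has sides of length $1$, right angles at the corners, and total angle $m\pi/2$ at the centre. It is $\CAT(0)$ because $m\geq 4$, and this is why the label $4$ is the limit of our method. Three consecutive corners span a convex Euclidean right triangle with legs of length $1$, whose hypotenuse has the centre of $\Pi$ as its midpoint. We call it a \textit{corner triangle}.

Let $T_m$ be the simply connected union of copies of $\Pi$ in which polygons meet only at corners, and each corner belongs to exactly two polygons. It is $\CAT(0)$. (Similar trees of polygons appear in \cite{Bes,Hae}.) Fix a polygon $\Pi_0$ and a corner $o$ of it. The automorphisms of $T_m$ that respect the orientations of the polygons act simply transitively on pairs consisting of a polygon and one of its corners. Hence they form the group
$$\langle\rho\rangle*\langle\tau\rangle\cong\Z/m*\Z/2,$$
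where $\rho$ rotates $\Pi_0$ one step forward and $\tau$ exchanges the two polygons at $o$.

Put $a\mapsto\rho\tau$ and $b\mapsto\tau\rho$. The word $aba\cdots$ of length $k$ goes to $\rho^k\tau^k$, and $bab\cdots$ goes to its conjugate by $\tau$. For $k=m$ both are equal to $\tau^m$, so $A_e$ acts on $T_m$. Let $a$ and $b$ act on $\R$ by $w\mapsto w+1$. We call $w$ the \textit{height}. Fix a parameter $0<t\leq\frac12$, the same for all edges, and give $T_m\times\R$ the product metric in which $\R$ has length element $t\,|dw|$.

\begin{lem}\label{Lemma:Action}
The diagonal action of $A_e$ on $T_m\times\R$ is free, proper and cocompact. Over each corner, the heights of the points in the orbit of $(o,0)$ form a coset of $m\Z$.
\end{lem}

\begin{proof}
Let $u=ab$, and let $\Delta$ be the word $aba\cdots$ of length $m$. For odd $m$ we have $A_e=\langle u,\Delta\mid u^m=\Delta^2\rangle$, with $u\mapsto\rho^2$ and $\Delta\mapsto\tau$. So the map to $\Z/m*\Z/2$ is onto and has kernel $\langle\Delta^2\rangle$. For even $m$ we have $A_e=\langle u,a\mid [u^{m/2},a]\rangle$ and $\Delta=u^{m/2}$. The image is the subgroup $\langle\rho^2\rangle*\langle\rho\tau\rangle$ of index two, which does not contain $\tau$, and the kernel is $\langle\Delta\rangle$.

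In both cases the image acts properly and cocompactly on $T_m$, and the kernel does so on $\R$. Hence the diagonal action is proper and cocompact. It is free because $A_e$, being an amalgam or an HNN extension of infinite cyclic groups, is torsion-free. Finally, $A_e$ is transitive on corners, and the stabilizer of $o$ is generated by $\Delta$, which raises the height by $m$.
\end{proof}

We identify $g\in A_e$ with $g(o,0)$, and we join it to $ga$ and $gb$ by geodesic segments. The four edges at $g$ lie over the four sides of polygons at $go$. The path $\dots,b^{-1},1,a,ab,\dots$ has vertices $(\rho^ko,k)$, so it is a helix on the boundary of the \textit{column} $\Pi_0\times\R$. By Lemma \ref{Lemma:Action} it contains all orbit points of this column. Therefore the Cayley graph of $A_e$ is embedded in $T_m\times\R$, and it meets each column in one helix.

\begin{defi}\label{Definition:Coordinates}
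Consider the column containing the path $a^{-1},1,b$. Let $x,y\geq0$ be the Euclidean coordinates on its corner triangle at $o$, with the $x$-axis under the edge $b$. The two bent walls crossing near $o$ are then $x=\frac14$ and $y=\frac14$. Together with the height we get the \textit{wall coordinates} $(x,y,w)$. In them $b=(1,0,1)$ and $a^{-1}=(0,1,-1)$, and the metric is
\begin{equation}\label{Equation:Metric}
dx^2+dy^2+t^2dw^2.
\end{equation}
\end{defi}

\begin{defi}
A \textit{slanted triangle} is the convex hull of three consecutive vertices of a helix. A \textit{vertical triangle} is the convex hull of $\{g,ga,gb\}$ or of $\{g,ga^{-1},gb^{-1}\}$.
\end{defi}

\begin{lem}\label{Lemma:Triangles}
Slanted and vertical triangles are Euclidean triangles. Two distinct ones can meet only inside the Cayley graph.
\end{lem}

\begin{proof}
A slanted triangle is the graph of an affine function on a corner triangle. A vertical triangle lies in the flat strip over a geodesic made of two sides of adjacent polygons. This gives the first claim.

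Let $\sigma_i$ be the slanted triangle of a given column whose middle vertex has height $i$. Its heights fill $[i-1,i+1]$, and the extreme values are taken only at vertices. So $\sigma_i$ and $\sigma_j$ share at most a vertex if $|i-j|\geq2$. The projections of $\sigma_i$ and $\sigma_{i+1}$ overlap in the triangle spanned by one side of $\Pi$ and the centre. The two affine functions agree on that side and differ by $1$ at the centre, so $\sigma_i\cap\sigma_{i+1}$ is an edge of the helix.

A slanted triangle meets the boundary of its column only in the helix, while vertical triangles lie in the boundaries of columns. Parametrize a side of a polygon by $s\in[0,1]$. Up to a shift of heights, the edges over it are $w=s+km$ for $k\in\Z$. The vertical triangles over it are given by $s\leq w-km\leq1$ and $0\leq w-km\leq s$, and they meet only along these edges.
\end{proof}

\section{The complex $Z_\Gamma$}\label{Section:Complex}

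From now on all labels of $\Gamma$ are at least $4$. Let $R$ be the rose with vertex $v$ and one petal of length $\sqrt{1+t^2}$ for each generator. For each edge $e$ the \textit{block} $Y_e=(T_{m_e}\times\R)/A_e$ contains an embedded rose with two petals, the image of the Cayley graph. Let $Y_\Gamma$ be obtained by gluing all blocks to $R$ along these roses. We name the triangles in blocks by the vertices of their lifts.

\begin{defi}\label{Definition:Z}
We define $Z_\Gamma$ by attaching two tetrahedra to $Y_\Gamma$ for each triangle $\{a,b,c\}$ of $\Gamma$ with a distinguished vertex $a$. Both carry the metric \eqref{Equation:Metric}, and the vertex $(0,0,0)$ is called the \textit{apex}.
\begin{itemize}
\item The \textit{upper tetrahedron} has vertices $(0,0,0)$, $(0,1,-1)$, $(1,0,1)$, $(-1,0,1)$, named $1,a^{-1},b,c$. Its faces at the apex are glued isometrically to the slanted triangles $(a^{-1},1,b)$ and $(a^{-1},1,c)$, and to the vertical triangle $(1,b,c)$.
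\item The \textit{lower tetrahedron} has vertices $(0,0,0)$, $(1,0,1)$, $(0,1,-1)$, $(0,-1,-1)$, named $1,a,b^{-1},c^{-1}$. Its faces at the apex are glued isometrically to the slanted triangles $(b^{-1},1,a)$ and $(c^{-1},1,a)$, and to the vertical triangle $(1,b^{-1},c^{-1})$.
\end{itemize}
\end{defi}

After subdivision $Z_\Gamma$ is a finite piecewise Euclidean complex.

\begin{lem}\label{Lemma:Fundamental_group}
The fundamental group of $Z_\Gamma$ is $A_\Gamma$, and the petals of $R$ represent the standard generators.
\end{lem}

\begin{proof}
Each tetrahedron collapses from its fourth face, so $Z_\Gamma$ deformation retracts onto $Y_\Gamma$. For $Y_\Gamma$ the statement follows from van Kampen's theorem.
\end{proof}

\begin{prop}\label{Proposition:Away_from_vertex}
The complex $Z_\Gamma$ is locally $\CAT(0)$ at every point other than $v$.
\end{prop}

\begin{proof}
By Lemma \ref{Lemma:Triangles}, a point outside $R$ lies in at most one slanted or vertical triangle. Near such a point $Z_\Gamma$ is a block, a tetrahedron, or a block with several tetrahedra glued along one convex triangle. In each case it is locally $\CAT(0)$.

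Near an interior point of the petal $b$, the complex is the product of an interval and the cone over a metric graph $\mathcal E$. We must show that every cycle in $\mathcal E$ has length at least $2\pi$.

For each neighbour $c$ of $b$, the block $Y_{\{b,c\}}$ is locally the half-space $y\geq0$, and the petal is the line $w=x$, $y=0$. The block therefore contributes an arc $I_c$ of length $\pi$. In order, the triangles $(1,b,c)$, $(1,b,bc)$, $(c^{-1},1,b)$, $(b,1,bc^{-1})$ determine points
$$n_c,\quad p_c,\quad q_c,\quad s_c$$
of $I_c$, where $n_c$ and $s_c$ are its ends. The two slanted triangles lie in the planes $w=x+y$ and $w=x-y$. So the three subarcs have lengths $\frac\pi2-\delta$, $2\delta$, $\frac\pi2-\delta$, where $\tan\delta=t/\sqrt{1+t^2}$. Note that $\delta<\pi/6$.

For each triangle $\{b,c,d\}$ of $\Gamma$, the dihedral angles of the tetrahedra contribute
\begin{itemize}
\item edges $q_cn_d$, $q_dn_c$, $p_cs_d$, $p_ds_c$ of length $\frac\pi2+\delta$, and
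\item \textit{long edges} $q_cq_d$ and $p_cp_d$ of length $\pi-2\delta$.
\end{itemize}
Here the edges at the points $q$ come from tetrahedra with apex at the start of the petal, and those at the points $p$ from tetrahedra with apex at its end.

The isometries $I_c\to[0,\pi]$ with $n_c\mapsto0$ extend to a $1$-Lipschitz function on $\mathcal E$. Hence a cycle through some $n_c$ and some $s_d$ has length at least $2\pi$. By symmetry it remains to consider an embedded cycle avoiding all $s_d$. It is composed of subarcs $p_cq_c$, of length $2\delta$, and of \textit{connections} of three kinds: long edges, paths $p_cn_cq_d$ of length $\pi$, and paths $q_cn_{c'}q_d$ of length $\pi+2\delta$.

Each connection joins two different arcs $I_c$ and $I_d$, so the cycle contains at least two of them. Three connections have total length at least $3\pi-6\delta>2\pi$. If there are exactly two, their total length is less than $2\pi$ in only two cases.
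\begin{itemize}
\item They are a long edge and a path $p_cn_cq_d$. Then the cycle also contains one of $p_cq_c$, $p_dq_d$.
\item They are $p_cp_d$ and $q_cq_d$. Then the cycle also contains both $p_cq_c$ and $p_dq_d$.
\end{itemize}
In both cases its length is exactly $2\pi$.
\end{proof}

\section{The link of the vertex}\label{Section:Link}

Let $L$ be the link of $v$ in $Z_\Gamma$. By Proposition \ref{Proposition:Away_from_vertex} it is locally $\CAT(1)$. Since $Z_\Gamma$ is the wedge of the complexes of the components of $\Gamma$, we assume in this section and the next that $\Gamma$ is connected and has an edge. The symbols $O(t)$ and $o(1)$ refer to $t\to0$ with $\Gamma$ fixed.

Let $\Lambda$ be the spherical lune of directions with $x,y\geq0$ in the metric \eqref{Equation:Metric}. We name a direction by any vector representing it, and we put (see Figure \ref{Figure:Lune})
\begin{align*}
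P&=(1,0,1), & U&=(1,1,2), & P_0&=(1,0,0), & N&=(0,0,1),\\
M&=(0,1,-1), & D&=(1,1,-2), & M_0&=(0,1,0), & S&=(0,0,-1).
\end{align*}
The arcs $PP_0$ and $MM_0$ have length $\varphi=\arctan t$. The isometry $(x,y,w)\mapsto(y,x,-w)$, called the \textit{flip}, exchanges the two rows. The words \textit{above} and \textit{below} refer to $w$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=5.5,yscale=0.9]
\fill[gray!15] (0,1)--(0.5,1)--(0,2)--cycle;
\fill[gray!45] (0,1)--(0.5,1)--(0,0)--cycle;
\draw[dashed] (0,2)--(0.5,1)--(0,0);
\draw[<->] (0,-2.2)--(0,2.6);
\draw[<->] (1,-2.2)--(1,2.6);
\draw[thick] (0.5,1)--(0,1)--(1,-1)--(0.5,-1);
\draw[line width=2.5pt] (0,0)--(0,1);
\draw[line width=2.5pt] (1,0)--(1,-1);
\node[left] at (0,1) {$P$};
\node[left] at (0,0) {$P_0$};
\node[right] at (1,-1) {$M$};
\node[right] at (1,0) {$M_0$};
\node[right] at (0.5,1) {$U$};
\node[left] at (0.5,-1) {$D$};
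\node at (0.5,2.5) {towards $N$};
\node at (0.5,-2.1) {towards $S$};
\node[left] at (0,-1.5) {$y=0$};
\node[right] at (1,1.5) {$x=0$};
\end{tikzpicture}
\caption{The lune $\Lambda$ in the chart $x+y=1$, where geodesics are straight lines. The light triangle is the image of half of a cap, and the dark one is the image of a fin.}
\label{Figure:Lune}
\end{figure}

Denote by $b^+$ and $b^-$ the points of $L$ given by the start and the end of the petal $b$. A block $Y_e$, with $e=\{a,b\}$, contributes two copies $\Lambda_{ab}$ and $\Lambda_{ba}$ of $\Lambda$, which share only their \textit{poles} $N_e$ and $S_e$. In $\Lambda_{ab}$ we have $M=a^-$ and $P=b^+$. The points $U$, $D$, $P_0$, $M_0$ are the directions towards $ba$, $a^{-1}b^{-1}$, $ba^{-1}$, $a^{-1}b$ respectively.

For each triangle $\{a,b,c\}$ of $\Gamma$, the corners of the tetrahedra contribute the following spherical triangles, for all orderings of $a,b,c$ and without repetitions.
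\begin{enumerate}
\item A \textit{large triangle} with vertices $(0,1,-1)$ and $(\pm1,0,1)$. It is attached along $PM\subset\Lambda_{ab}$, along $PM\subset\Lambda_{ac}$, and along the union of the arcs $PN$ of $\Lambda_{cb}$ and $\Lambda_{bc}$. This is the apex corner of an upper tetrahedron.
\item A \textit{cap} with vertices $(1,0,1)$ and $(1,\pm1,2)$. It is attached along $PU\subset\Lambda_{ab}$ and $PU\subset\Lambda_{cb}$. This is the corner at $1$ of the upper tetrahedron with apex $b$ and other vertices $1,ba,bc$.
\item A \textit{fin} with vertices $P,U,P_0$. It is attached along $PU\subset\Lambda_{ab}$ and $PP_0\subset\Lambda_{cb}$. This is the corner at $1$ of the lower tetrahedron with apex $b$ and other vertices $ba,1,bc^{-1}$.
\end{enumerate}
The remaining corners are the flipped copies of these, and they bear the same names. Thus the flip extends to an isometry of $L$ taking $\Lambda_{ab}$ to $\Lambda_{ba}$. Caps and fins are called \textit{flaps}. The boundaries of the large triangles are the short loops mentioned in the Introduction.

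\begin{defi}[folding map]
Let $B$ be the graph with vertices $a^\pm$ for $a\in V$, and with an edge $a^-b^+$ of length $\pi/2$ for each ordered pair of adjacent vertices of $\Gamma$. It is simple and bipartite, so its spherical suspension $\Sigma B$ is $\CAT(1)$. This suspension has one lune for each $\Lambda_{ab}$. The coordinates above define a $1$-Lipschitz \textit{folding map} $f\colon L\to\Sigma B$, which is an isometric embedding on each lune, large triangle and flap. Here a large triangle or a cap is mapped into two adjacent lunes, and the fin in (3) into the lune of $\Lambda_{ab}$.

Evaluating $x$ and $y$ on unit vectors, we obtain nonnegative continuous functions $x,y$ on $\Sigma B$, and hence on $L$.
\end{defi}

\begin{defi}[pages]
Cut each $\Lambda_{ab}$ along $PM$, and each large triangle along its axis of symmetry, called its \textit{median}. The pieces are \textit{pages}. An \textit{upper page} is a copy of the triangle $PMN$, and a \textit{lower page} is a copy of $PMS$. The two halves of $\Lambda_{ab}$ are \textit{principal} pages.
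\end{defi}

\begin{rem}\label{Remark:Incidences}
The description of $L$ gives the following incidences, together with their flipped versions.
\begin{itemize}
\item The cells along an arc $PM$ are pages, all over the same lune of $\Sigma B$.
\item The cells along an arc $PN$, or along a median $MN$, are upper pages over pairwise distinct lunes.
\item An arc $PU$ runs inside a principal upper page. Caps are attached to it from above and fins from below.
\item The cells along an arc $MM_0$ are one principal upper page and some fins.
\item The open arc $M_0N$ of a principal upper page, and the open third side of a flap, belong to only one cell. We call them \textit{free}. A closed local geodesic which meets a free side runs along it.
\end{itemize}
\end{rem}

The pages form a simplicial complex $L'\subset L$ with vertices $a^\pm$, $N_e$, $S_e$. Up to the flip, its edges are
\begin{equation}\label{Equation:Edges}
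\begin{aligned}
&a^-b^+ &&\text{if $a$ and $b$ are adjacent in $\Gamma$},\\
&b^+N_e &&\text{if } b\in e,\\
&a^-N_e &&\text{if $a\in e$, or $a$ is adjacent to both ends of $e$}.
\end{aligned}
\end{equation}
Let $F$ be this complex with the all-right metric.

\begin{lem}\label{Lemma:Limit}
The complex $F$ is $\CAT(1)$. There are maps $L\to F$ which fix the vertices of $L'$ and change all distances by $o(1)$.
\end{lem}

\begin{proof}
A set of pairwise adjacent vertices contains at most one $a^-$, one $b^+$ and one pole. If $a^-,b^+,N_e$ are pairwise adjacent, then $e=\{b,c\}$, where either $c=a$ or $\{a,b,c\}$ is a triangle. In both cases they span a page. Hence $F$ is flag.

The pages converge to all-right triangles, so $L'$ with its length metric is $(1+o(1))$-bi-Lipschitz to $F$. Every point of a flap is within $O(t)$ of $L'$. Flaps are isometrically embedded, so two points of $L'$ are joined by a shortest path in $L$ that crosses each flap at most once. Pushing one crossing onto the two attached sides adds $O(t)$ to the length. The number of flaps does not depend on $t$, so distances in $L'$ and in $L$ differ by $O(t)$.
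\end{proof}

\section{Lack of short geodesics in the link}\label{Section:No_short_loops}

This section contains the proof of the following theorem.

\begin{theorem}\label{Theorem:Link}
For all sufficiently small $t$ the link $L$ is $\CAT(1)$.
\end{theorem}

Suppose that the theorem fails for a sequence of values $t\to0$. For each of them, Theorem \ref{Theorem:Bowditch} provides a systole $\gamma$ of length $\ell<2\pi$. We will follow $\gamma$ through the cells of $L$, developing them on the sphere as in \cite{Cha04,EM}. Since $f$ is $1$-Lipschitz,
\begin{equation}\label{Equation:No_antipodes}
\text{no two points of $f(\gamma)$ are at distance $\pi$ in $\Sigma B$.}
\end{equation}

\subsection{Crossing the flaps}

We say that $\gamma$ \textit{crosses} a flap if it contains a point of the flap outside the two attached sides. As the third side is free, such a point lies on a \textit{chord}. This is a geodesic segment of $\gamma$ which joins the two attached sides and avoids their common vertex.

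\begin{rem}\label{Remark:Leaving}
Suppose that a chord ends at a point $u$ of $PU$ and makes an angle $\eta>0$ with the arc $uP$. Then $f(\gamma)$ leaves $u$ at an angle at most $\eta$ to the prolongation of $Pu$. For $u\neq U$ the angle is exactly $\eta$. The link of $U$ is a circle of length $2\pi$, coming from the principal page, together with one arc of length $O(t)$ for each flap. These arcs are attached at the direction of $P$. So for $u=U$ the claim follows from the fact that the two directions of $\gamma$ are at least $\pi$ apart. In this case $\gamma$ continues in the principal page.
\end{rem}

\begin{lem}\label{Lemma:Caps}
The systole crosses no cap.
\end{lem}

\begin{proof}
Up to the flip, a chord of a cap has ends $u=(1,y_1,1+y_1)$ and $u'=(1,-y_2,1+y_2)$, with $0<y_1,y_2\leq1$. It lies in the plane $w=\alpha x+\beta y$, where
$$\alpha=1+\frac{2y_1y_2}{y_1+y_2}\in(1,2],\qquad \beta=\frac{y_1-y_2}{y_1+y_2}\in(-1,1).$$
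This plane and the plane $w=x+y$ of $PU$ both make an angle $O(t)$ with the plane $w=0$. So, by Remark \ref{Remark:Leaving}, the longitude $\arctan(y/x)$ is strictly increasing when $\gamma$ leaves $u$. Longitude is monotone along a great circle, so $\gamma$ does not reach $y=0$ in the next cell. If this cell were a flap, $\gamma$ would run transversally into its free side. Hence it is the principal upper page.

By Remark \ref{Remark:Leaving} again, in this page $\gamma$ satisfies $w\geq\alpha x+\beta y>x-y$. So it misses $PM$, and it meets $MN$ transversally at a point $(0,1,\beta_1)$ with $\beta_1\geq\beta$. Since $M_0N$ is free, $\beta_1\leq0$. The same argument at $u'$ gives a point $(0,1,\beta_2)$ of the other lune, with $-\beta\leq\beta_2\leq0$. Therefore $\beta_1=\beta_2=0$. These two points are mapped by $f$ to distinct vertices $a^-,c^-$ of $B$, which contradicts \eqref{Equation:No_antipodes}.
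\end{proof}

\begin{lem}\label{Lemma:Fins}
The following statements and their flipped versions hold.
\begin{enumerate}
\item If a chord of a fin ends at $U$, then it starts at $P_0$, and $\gamma$ continues along the arc $UM_0$ of the principal upper page.
\item Suppose that $\gamma$ leaves a point $q\neq P$ of an arc $PP_0$ into the interior of the principal lower page. Then the great circle that it follows does not meet the side $PM$ of this page.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The reflection exchanging $x$ and $y$ fixes $U$, preserves the plane $w=x+y$ and takes $P_0$ to $M_0$. So the angle between $UM_0$ and the prolongation of $PU$ is equal to the angle of the fin at $U$. By Remark \ref{Remark:Leaving}, $\gamma$ leaves $U$ into the sector $2x\leq w\leq2y$ of the principal page. It therefore meets $MN$ transversally at a point $(0,1,\beta)$ with $0\leq\beta\leq2$. Since $M_0N$ is free, $\beta=0$. This is possible only if the chord is the third side $P_0U$.

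(2) Write $q=(1,0,\alpha)$, where $0\leq\alpha<1$, and let $w=\alpha x+\beta y$ be the plane in question. The directions at $q$ in the page form an arc of length $\pi$, so on the other side of $q$ the systole follows a chord of a fin. This chord reaches the plane $w=x+y$. Hence it lies in a plane $w=\alpha x+\beta'y$ with $\beta'>1$. The angles which the two directions of $\gamma$ make with $qP$ add up to at least $\pi$, so $\beta\leq-\beta'<-1$. Thus $\alpha x+\beta y<x-y$ at all points of the lune other than the poles.
\end{proof}

\subsection{Excursions between nodes}

\begin{defi}
The \textit{positive node} $K_b^+$ is the union of the arcs $PP_0\subset\Lambda_{ab}$ over all $a$. The \textit{negative node} $K_a^-$ is the union of the arcs $MM_0\subset\Lambda_{ab}$ over all $b$. These are stars with centres $b^+$ and $a^-$ and with arms of length $\varphi$. Each pole is also called a node, so the nodes correspond to the vertices of $F$.

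An \textit{excursion} is an arc of $\gamma$ whose ends lie in nodes and whose interior misses all nodes. It is \textit{special} if it lies in a side of a page, or if it is the broken path $P_0UM_0$ of Lemma \ref{Lemma:Fins}(1) or its flip. Otherwise it is \textit{ordinary}.
\end{defi}

Note that every chord of a fin has one end in a node. A special excursion has length $\frac\pi2+O(t)$. Either it joins a positive and a negative node, or it is an arc of a meridian joining a pole to a positive or negative node.

By Lemmas \ref{Lemma:Caps} and \ref{Lemma:Fins}(1), an ordinary excursion changes cells only by crossing a common edge transversally at an interior point. The same holds for the whole of $\gamma$ if it misses all nodes.

\begin{lem}\label{Lemma:Conjugate}
An arc of $\gamma$ that misses all nodes has length at most $\pi$.
\end{lem}

\begin{proof}
A longer arc is not part of a special excursion. Developing the cells that it traverses, we obtain a spherical strip around an arc of a great circle, together with a length-preserving map from the strip to $L$. An arc of a great circle of length greater than $\pi$ can be shortened by an arbitrarily small smooth deformation fixing its ends. This contradicts the definition of a systole.
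\end{proof}

By Remark \ref{Remark:Incidences}, the image of an ordinary excursion in $\Sigma B$ is a local geodesic except at finitely many \textit{bounces}. At a bounce the excursion passes between two cells that lie on the same side of an arc $PM$, $PU$ or $MD$, and its image is reflected in that arc. The velocity then changes by a positive multiple of the normal vector pointing to that side. Since caps are not crossed, there are four kinds of bounces:
\begin{center}
\begin{tabular}{l|c|c}
bounce & side & jump of $y'$\\ \hline
above $PM$ & $w-x+y\geq0$ & positive\\
below $PU$ & $x+y-w\geq0$ & positive\\
above $MD$ & $w+x+y\geq0$ & positive\\
below $PM$ & $x-y-w\geq0$ & negative
\end{tabular}
\end{center}
The jumps of $x'$ and $y'$ are $O(t)$. Between bounces we have $y''=-y$ as long as $y>0$, and $x''=-x$ as long as $x>0$.

\begin{prop}\label{Proposition:Excursions}
Every ordinary excursion joins a positive node and a negative node, and has length $\frac\pi2+O(t)$.
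\end{prop}

\begin{proof}
Let $\sigma\colon[0,\lambda]\to L$ be an ordinary excursion, parametrized by arc length, which starts in a positive node or at a pole $N_e$. Then $\lambda\leq\pi$ by Lemma \ref{Lemma:Conjugate}. We have $y(0)=0$, and $y'(0)>0$ because $\sigma$ is not special. If $y'$ jumps by $k_i$ at the times $r_i$, then up to the first positive zero of $y$ we have
\begin{equation}\label{Equation:Sturm}
y(r)=y'(0)\sin r+\sum_{r_i<r}k_i\sin(r-r_i).
\end{equation}

\textbf{Step 1: there is no bounce below $PM$.} Suppose that the first such bounce occurs at a time $r_*$. By \eqref{Equation:Sturm}, $y>0$ on $(0,r_*]$. Before the time $r_*$ the excursion has not met a negative node, so it has not crossed a fin attached along $MD$. Hence it can have entered a lower page only through the side $PM$, through the side $MS$, or at time $0$ at a point of $PP_0$.

Let $Q$ be the lower page in which $\sigma$ arrives at the bounce. The segment of $\sigma$ in $Q$ cannot have both ends on $PM$. By Lemma \ref{Lemma:Fins}(2) it does not start on $PP_0\setminus\{P\}$ either. So it starts on $MS$, and $\sigma$ comes from another lower page $Q'$. The segment in $Q'$ starts on $PM\setminus\{M\}$ or on $PP_0$.

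Develop $Q'\cup Q$ as the region $y\geq0$, $w\leq|x|-y$, with $x\geq0$ on $Q'$. The two segments then lie in one plane $w=\alpha x+\beta y$. They cross $x=0$ below $M$, so $\beta<-1$. If the first segment starts on $PP_0$, then $\alpha\geq0$. If it starts at a point $(x_0,y_0,x_0-y_0)$ of $PM$, then $(\alpha-1)x_0=-(\beta+1)y_0\geq0$, and again $\alpha\geq0$. At the points of $\sigma$ in $Q$ we have $x\leq0<y$, and therefore
$$w=\alpha x+\beta y<-y\leq|x|-y.$$
So $\sigma$ does not reach the side $PM$ of $Q$, a contradiction.

\textbf{Step 2: the ends of $\sigma$.} By Step 1 all $k_i$ are positive. So \eqref{Equation:Sturm} gives $y>0$ on $(0,\lambda]$, unless $\lambda=\pi$ and there are no bounces at all. In that case $f\circ\sigma$ would be a geodesic of length $\pi$, contrary to \eqref{Equation:No_antipodes}. Thus $y(\lambda)>0$, which means that $\sigma$ ends in a negative node.

Using the flip, we see that an ordinary excursion starting in a negative node or at a pole $S_e$ ends in a positive node. Applying these two statements to both orientations of an ordinary excursion, we conclude that one of its ends is in a positive node and the other is in a negative node.

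\textbf{Step 3: the length of $\sigma$.} Now $\sigma$ starts in a positive node, so $x(0)=1+O(t)$ and $x'(0)=O(t)$. On an interval where $x,y>0$ there are at most three bounces: one on leaving a fin, one at $PM$, and one on entering a fin. By the analogue of \eqref{Equation:Sturm} for $x$, the first zero of $x$ is $r_0=\frac\pi2+O(t)$, and $|x'(r_0)|=1+O(t)$. If $\sigma$ continues, the same formula gives $x(r)=(1+O(t))\sin(r-r_0)>0$ for $r_0<r\leq\lambda$. But $x(\lambda)=0$, so $\lambda=r_0$.
\end{proof}

\begin{lem}\label{Lemma:Four}
After passing to a subsequence of the values of $t$, the systole has exactly four excursions. The four nodes that they join correspond to a cycle in $F$ whose opposite vertices are distinct and not adjacent.
\end{lem}

\begin{proof}
We first check that $\ell\geq1$. The nodes are disjoint trees, so if $\gamma$ meets a node, then it contains an excursion and $\ell\geq\frac\pi2-O(t)$. Otherwise $\gamma$ lies in $L'$ and misses its vertices. For small $t$, each point of $L'$ is at distance less than $1$ from a vertex, and the ball of radius $\frac32$ in $L'$ around a vertex is a spherical cone. If $\ell<1$, then $\gamma$ lies in such a ball. The cosine $h$ of the distance to the centre then satisfies $h''=-h<0$ along $\gamma$, which is impossible for a periodic function.

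By Lemma \ref{Lemma:Limit} and the compactness of $F$, a subsequence of the systoles converges to an isometrically embedded circle in $F$, of length between $1$ and $2\pi$. Since $F$ is $\CAT(1)$, this length is $2\pi$. So $\ell\to2\pi$, and $\gamma$ meets a node by Lemma \ref{Lemma:Conjugate}. Each excursion has length $\frac\pi2+O(t)$, and each arc of $\gamma$ inside a node has length at most $2\varphi$. Hence there are four excursions. In the limit, consecutive nodes are at distance $\pi/2$ and opposite nodes are at distance $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:Link}]
Consider the four nodes of Lemma \ref{Lemma:Four}. By \eqref{Equation:No_antipodes} they do not include poles of both kinds. Using the flip, we may assume that none of them is an $S_e$.

On a negative node we have $x=0$ and $w\leq0$. On a positive node, and at $N_e$, we have $y=0$ and $w\geq0$. Two such vectors have nonpositive scalar product, so every excursion with an end in a negative node has length at least $\pi/2$. Since $\ell<2\pi$, some excursion has no end in a negative node. It joins $b^+$ to $N_e$, for some edge $e=\{b,c\}$.

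Write the cycle as $N_e,b^+,z,z'$. By \eqref{Equation:Edges}, the vertex $z'$ is either $c^+$ or a vertex $a^-$.

\textbf{Case where $z'=c^+$.} Then $z$ is a common neighbour of $b^+$ and $c^+$ other than $N_e$. So $z=a^-$, with $a$ adjacent to $b$ and $c$. But then $z$ is adjacent to $N_e$, contrary to Lemma \ref{Lemma:Four}.

\textbf{Case where $z'=a^-$.} As $a^-$ is adjacent to $N_e$ but not to $b^+$, we have $a=b$. Then $z$ is a common neighbour of $b^+$ and $b^-$, so $z=N_{e'}$ with $e'=\{b,d\}$ and $d\neq c$. By Proposition \ref{Proposition:Excursions} all four excursions are arcs of meridians. The two at $b^+$ have length $\frac\pi2-\varphi$. The other two are the arcs $NM_0$ of $\Lambda_{bc}$ and $\Lambda_{bd}$, of length $\frac\pi2$. They end at two different leaves of the star $K_b^-$, so $\gamma$ contains an arc of length $2\varphi$ in this star. Altogether $\ell\geq2\pi$, a contradiction.
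\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{MainTheorem:CAT0}}]
Choose $t$ so small that Theorem \ref{Theorem:Link} applies to every component of $\Gamma$ that has an edge. Isolated vertices of $\Gamma$ add only isolated points to the link of $v$. Hence $Z_\Gamma$ is locally $\CAT(0)$ at $v$, and by Proposition \ref{Proposition:Away_from_vertex} it is so at all other points. By Lemma \ref{Lemma:Fundamental_group} its fundamental group is $A_\Gamma$.
\end{proof}

\section{Parabolic subgroups and the Baum--Connes conjecture}\label{Section:Consequences}

The complex $Z_\Gamma$ depends only on $\Gamma$ and $t$. Therefore Theorem \ref{MainTheorem:Convex} follows by doubling.

\begin{proof}[\textbf{Proof of Theorem \ref{MainTheorem:Convex}}]
For a full subgraph $\Gamma'$ of $\Gamma$, let $\widehat\Gamma$ be the union of two copies of $\Gamma$ glued along $\Gamma'$. Choose $t$ so small that $Z_\Gamma$ and all of the finitely many complexes $Z_{\widehat\Gamma}$ are locally $\CAT(0)$.

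Every edge and every triangle of $\widehat\Gamma$ lies in one of the two copies. So $Z_{\widehat\Gamma}$ is the double of $Z_\Gamma$ along $Z_{\Gamma'}$, and $Z_{\Gamma'}$ is the fixed set of the isometry exchanging the copies. Short geodesics are unique, so this fixed set is locally convex in the double, and hence in $Z_\Gamma$. By \cite[II.4.14]{BH}, the universal cover of $Z_{\Gamma'}$ embeds as a closed convex subset of the universal cover of $Z_\Gamma$. The subgroup generated by the vertices of $\Gamma'$ acts on it cocompactly.
\end{proof}

The last argument is the one used in \cite{CHR,Hae} for the groups previously known to be $\CAT(0)$.

\begin{proof}[Proof of Corollary \ref{Corollary:BC}]
Ciobanu, Holt and Rees \cite{CHR} proved that Artin groups of extra-large type have the rapid decay property. By Lafforgue's theorem \cite{Laf}, a $\CAT(0)$ group with rapid decay satisfies the Baum--Connes conjecture. Theorem \ref{MainTheorem:CAT0} completes the proof.
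\end{proof}

\end{document}
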